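\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\PSL}{\mathrm{PSL}_2(\ZZ)}
\newcommand{\mk}{\mathord{\#}}
\newcommand{\bl}{\mathord{\circ}}
\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Translation numbers in the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite generating sets of the mapping class group of a surface of genus at least five for which some element has a transcendental translation number. The same construction applies to braid groups and to a group that is virtually a product of free groups. Thus Gromov's rationality theorem for hyperbolic groups extends neither to biautomatic groups nor to CAT(0) groups. We also show that, for a suitable fixed generating set, it is undecidable whether the translation number of a given mapping class is an integer.
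\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an orientable surface of finite type without boundary, and let $\Map(S)$ be its mapping class group. A finite generating set $\calS$ of a group $G$ determines a word length $\norm{\cdot}_\calS$, and the \emph{translation number} of $g\in G$ is
\[
\tau_\calS(g)=\lim_{k\to\infty}\frac{\norm{g^k}_\calS}{k}.
\]
Gromov proved that in a hyperbolic group these numbers are rational for every generating set \cite{Gr,De}. Gersten and Short made translation numbers a basic tool in the study of biautomatic groups \cite{GS}. This raises the question of whether rationality persists in that class, and more generally under non-positive curvature.

There is a good deal of evidence that it might. Translation numbers are rational for several classes of small cancellation groups with their given generators \cite{Ka}, for the braid group $B_3$ with the Artin generators \cite{Sa}, and for all Garside groups with the generating set of simple elements \cite{LL}. The action of $\Map(S)$ on the curve graph has rational translation lengths \cite{Bo}. In any Cayley graph of $\Map(S)$, a pseudo-Anosov element has a power that preserves a geodesic \cite[Proposition 5.4]{RV}, so its translation number is rational too. Irrational values do occur in solvable groups, by work of Conner \cite{Co}. To our knowledge, none was known in a biautomatic or CAT(0) group.

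In this paper, we answer the question in the negative.

\begin{theorem}\label{Thm:Main}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $\Map(S)$, where $S$ has genus at least $5$;
\item the braid group $B_m$, where $m\geq 15$;
\item the wreath product $\PSL\wr\Sym(5)$.
\end{enumerate}
Every finite generating set of $G$ is contained in a finite generating set $\calS$ such that $\tau_\calS(g)$ is transcendental for some $g\in G$.
\end{theorem}

Braid groups are biautomatic \cite{Ch}, and the third group acts properly and cocompactly on a product of five trees. Note also that no non-trivial power of $g$ can preserve a bi-infinite geodesic in the Cayley graph. Hence the result quoted above for pseudo-Anosov elements fails for reducible ones.

The groups in Theorem~\ref{Thm:Main} have solvable word problem, so each length $\norm{g^k}_\calS$ can be computed. The limit behaves differently.

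\begin{theorem}\label{Thm:Undecidable}
The set $\calS$ in Theorem~\ref{Thm:Main} can be chosen so that, in addition, no algorithm decides from a word representing $g$ whether $\tau_\calS(g)$ is an integer.
\end{theorem}

Our generating sets are built for the purpose. We make no claim about the Artin or Humphries generators, or about surfaces of genus less than five.

\subsection*{Outline of proof}
The method comes from the construction of explicit geodesics by Rafi and Verberne \cite[Section 2]{RV}. They adjoin generators $D_\alpha^nD_\beta^{-1}$, where $D_\alpha$ and $D_\beta$ are commuting Dehn twists. Each such generator does a large amount of twisting and leaves a small error, which is removed by the next generator, and so on. The resulting telescoping word is certified to be a geodesic by a homomorphism to $\ZZ$ that is maximal on the new generators. Its length is a geometric series.

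We keep this scheme and let the error carry information. In Section~\ref{Sec:Words}, the error at the $k$-th stage is a power of a word describing a Turing machine at time $k$, and its exponent is halved at each stage. The terms of the geometric series are then switched on and off by the machine. (Encoding computations in products of free groups goes back to Mihailova \cite{Mi}.) This gives an upper bound for a translation number.

The matching lower bound needs a quasimorphism in place of the homomorphism. We define it on $\PSL$ in Section~\ref{Sec:phi} and extend it to $G$ in Section~\ref{Sec:Extension}. In Section~\ref{Sec:Lower}, we prove that the two bounds agree and deduce the theorems.

\section{Finding Explicit Words}\label{Sec:Words}

In this section, we define the generating sets and write down short words for the powers of certain elements.

A \emph{quasimorphism} is a function $f\colon G\to\mathbb{R}$ whose \emph{defect} $\sup|f(gh)-f(g)-f(h)|$ is finite. It is \emph{homogeneous} if $f(g^k)=kf(g)$ for all $g$ and all $k\in\ZZ$. Every quasimorphism is within bounded distance of its homogenization $\lim f(g^k)/k$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements; see \cite[Section 2.2]{Ca}.

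Let $\sigma_1,\sigma_2$ be the Artin generators of $B_3$. The standard surjection $B_3\to\PSL$ sends $\sigma_1$ and $\sigma_2^{-1}$ to
\[
L=\begin{pmatrix}1&1\\0&1\end{pmatrix}
\qquad\text{and}\qquad
R=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
We use it to regard functions on $\PSL$ as functions on $B_3$.

\begin{definition}\label{Def:Admissible}
A finitely generated group $G$ is \emph{admissible} if there are homomorphisms $\iota_1,\dots,\iota_5\colon B_3\to G$ with the following properties.
\begin{itemize}
\item[(A1)] Their images commute with each other.
\item[(A2)] For each $\pi\in\Sym(5)$ there is $t_\pi\in G$ with $t_\pi\,\iota_j(\beta)\,t_\pi^{-1}=\iota_{\pi(j)}(\beta)$ for all $j$ and $\beta$.
\item[(A3)] For each homogeneous quasimorphism $\phi$ on $\PSL$ with $\phi(L)=0$, there is a homogeneous quasimorphism $\Psi$ on $G$ with $\Psi\circ\iota_1=\phi$.
\end{itemize}
\end{definition}

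We show in Section~\ref{Sec:Extension} that the groups of Theorem~\ref{Thm:Main} are admissible. Next, we fix a convenient model of computation. We write $\overline w$ for the word $w$ read backwards and $|w|$ for its number of letters.

\begin{definition}
A \emph{machine} consists of a finite set $\Sigma$ of tape letters containing a blank $\bl$, a disjoint finite set $H$ of head letters, some of which are \emph{marked}, and a function $\delta$. This function assigns to each word in $\Sigma H\Sigma$ a word of length three with one head letter and two tape letters.

A \emph{configuration} is a word $u$ in $\Sigma\cup H$ with exactly one head letter, which is neither its first nor its last letter. Let $u'$ be the result of applying $\delta$ to the head letter and its two neighbors. The \emph{successor} of $u$ is the configuration
\[
u^+=\bl\,\overline{u'}\,\bl .
\]
\end{definition}

Every deterministic Turing machine is simulated step for step by such a machine. A head letter records the state, the scanned symbol, and the parity of the time. At odd times, left and right are exchanged to account for the reversal. A machine that has halted stays in its halting state.

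Set $b(u)=1$ if the head letter of $u$ is marked, and $b(u)=0$ otherwise. Put $u_0=u$ and $u_{k+1}=u_k^+$, and define
\[
p(u)=\sum_{k\geq0}\frac{b(u_k)}{2^{k+1}}\in[0,1].
\]
The binary digits of $p(u)$ record the times at which the head is marked, and
\begin{equation}\label{Eq:p}
2p(u)=b(u)+p(u^+).
\end{equation}

Fix an admissible group $G$, a finite generating set $\calS_0$, and a machine. Introduce two more letters $\mk$ and $c$. Choose distinct integers $j(x)\geq2$ for $x\in\Sigma\cup H\cup\{\mk,c\}$ and set
\[
\enc{x}=\sigma_1\sigma_2^{-j(x)}\in B_3 .
\]
Extend $\enc{\cdot}$ multiplicatively to words, and let $z=\iota_5\enc{c}$.

A \emph{rule} is one of the following pairs $\rho=(\ell_\rho,r_\rho)$ of words:
\[
(x,x)\ \text{ for }x\in\Sigma,\qquad
(v,\delta(v))\ \text{ for }v\in\Sigma H\Sigma,\qquad
(\mk,\ \bl\mk\bl),\qquad
(\emptyset,\emptyset).
\]
Let $e(\rho)=1$ if $\ell_\rho$ contains a marked head letter, and $e(\rho)=0$ otherwise. For an integer $N\geq3$, define
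\[
s_\rho=z^{N-e(\rho)}\;\iota_1\enc{\ell_\rho}\;\iota_2\enc{\ell_\rho}\;\big(\iota_3\enc{\overline{r_\rho}}\big)^{-1},
\qquad
\calS_N=\calS_0\cup\{s_\rho : \rho\text{ is a rule}\}.
\]
The empty rule gives the generator $z^N$.

For a sequence of rules $W=\rho_1\cdots\rho_n$, let $s_W=s_{\rho_1}\cdots s_{\rho_n}$ and $e(W)=\sum e(\rho_i)$. Let $\ell_W$ and $r_W$ be the concatenations of the left and right sides. By (A1),
\begin{equation}\label{Eq:sW}
s_W=z^{N|W|-e(W)}\;\iota_1\enc{\ell_W}\;\iota_2\enc{\ell_W}\;\big(\iota_3\enc{\overline{r_W}}\big)^{-1}.
\end{equation}
Finally, to each configuration $u$ we associate the element
\[
g_u=z^{N(2|u|+2)}\;\iota_1\enc{u\mk}\;\iota_2\enc{u\mk}.
\]

\begin{proposition}\label{Prop:Upper}
For every $N\geq3$ and every configuration $u$,
\[
\tau_{\calS_N}(g_u)\leq 2|u|+2+\frac{2p(u)}{N}.
\]
\end{proposition}

\begin{proof}
Write $\norm{\cdot}$ for $\norm{\cdot}_{\calS_N}$, and set
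\[
X_k=\enc{u_k\mk},\qquad y_k=\iota_1(X_k)\,\iota_2(X_k),\qquad b_k=b(u_k).
\]
Let $W_k$ be the sequence of non-empty rules with $\ell_{W_k}=u_k\mk$. It has one rule for the head and its neighbors, one for each other tape letter, and one for $\mk$. So $e(W_k)=b_k$, and the length of $W_k$ is
\[
n_k=|u_k|-1=|u|+2k-1 .
\]
We have $r_{W_k}=u_k'\bl\mk\bl$. For $t\geq1$, the reverse of $(r_{W_k})^t$ satisfies
\[
\big(\bl\mk\bl\,\overline{u_k'}\big)^t\,(\bl\mk)=(\bl\mk)\,(u_{k+1}\mk)^t .
\]
By Equation~\eqref{Eq:sW}, conjugating $s_{W_k}^{\,t}$ by the inverse of $\iota_3\enc{\bl\mk}$ therefore gives
\[
E_3=z^{t(Nn_k-b_k)}\;y_k^t\;\iota_3(X_{k+1})^{-t}.
\]
Conjugating further by $t_{(3\,4)}$ gives the element $E_4$ defined by the same formula with $\iota_4$ in place of $\iota_3$. With $\pi=(1\,3)(2\,4)$, we obtain
\[
z^{2t(Nn_k-b_k)}\,y_k^{2t}=E_3\,E_4\;t_\pi\, y_{k+1}^t\,t_\pi^{-1}.
\]
The conjugating elements do not depend on $k$ or $t$, and $t_\pi$ commutes with $z$. Hence there is a constant $C$ such that, for all $k$, $t$ and $a\in\ZZ$,
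\begin{equation}\label{Eq:Step}
\norm{z^{a+2t(Nn_k-b_k)}\,y_k^{2t}}\leq 2t\,n_k+\norm{z^a\,y_{k+1}^t}+C .
\end{equation}

Let $M=N(2|u|+2)$, so that $g_u^{2^K}=z^{2^KM}y_0^{2^K}$. Apply Equation~\eqref{Eq:Step} for $k=0,\dots,K-1$, with $2t=2^{K-k}$. The result is
\[
\norm{g_u^{2^K}}\leq \Lambda+\norm{z^a\,y_K}+CK,
\]
where
\[
\Lambda=\sum_{k<K}2^{K-k}n_k
\qquad\text{and}\qquad
a=2^KM-N\Lambda+\sum_{k<K}2^{K-k}b_k .
\]
Since $\sum_{k\geq0}2^{-k}n_k=2|u|+2$, we have $a\geq0$. Using the generator $z^N$, we get $\norm{z^a}\leq a/N+O(1)$. Also $\norm{y_K}=O(K)$. Thus
\[
\norm{g_u^{2^K}}\leq 2^K\,\frac{M+2p(u)}{N}+O(K).
\]
Divide by $2^K$ and let $K\to\infty$.
\end{proof}

\section{The Quasimorphism $\phi$}\label{Sec:phi}

In this section, we construct a quasimorphism on $\PSL$ that assigns the value $p(u)$ to the configuration $u$. It is a weighted form of the counting construction of Brooks \cite{Br}. As in \cite{Ro}, infinitely many patterns can be counted at once because they barely overlap.

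For a word $w$ in $\Sigma\cup H\cup\{\mk\}$, let $P(w)$ be the sum of $p(u)$ over all occurrences in $w$ of subwords $\mk u\mk$ with $u$ a configuration.

\begin{proposition}\label{Prop:phi}
There are a homogeneous quasimorphism $\phi$ on $\PSL$ and a constant $C_0$ such that
\[
\phi(L)=0,\qquad \phi\enc{c}=1,\qquad \phi\enc{u\mk}=p(u),\qquad |\phi\enc{w}-P(w)|\leq C_0
\]
for every configuration $u$ and every word $w$ in $\Sigma\cup H\cup\{\mk\}$.
\end{proposition}

\begin{proof}
The group $\PSL$ acts on the trivalent tree dual to the Farey tessellation, preserving the cyclic order at each vertex. A geodesic between midpoints of edges has a \emph{turning word} in $L$ and $R$, with one letter for each vertex it passes. Reversing the geodesic reverses this word and exchanges $L$ with $R$. There is a midpoint $o$ such that, for each positive word $V$ in $L$ and $R$, the geodesic from $o$ to $Vo$ has turning word $V$.

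Regard $\enc{x}$ as the word $LR^{j(x)}$. Call the following words \emph{patterns}: the word $\enc{c}L$, with weight $1$, and for each configuration $u$ the word $\enc{\mk u\mk}L$, with weight $p(u)$. A pattern of the second kind begins with $\enc{\mk}L$, ends with it, and contains it nowhere else. Consequently, a letter of any word lies in at most five occurrences of patterns.

Let $\kappa(x,y)$ be the total weight of the occurrences of patterns in the turning word from $x$ to $y$. Set $F(x,y)=\kappa(x,y)-\kappa(y,x)$. Three midpoints $x_1,x_2,x_3$ span a tripod. In the sum
\[
F(x_1,x_2)+F(x_2,x_3)+F(x_3,x_1),
\]
the occurrences lying within one leg cancel. Boundedly many occurrences meet the center, and their weights are at most $1$. So $f(g)=F(o,go)$ is a quasimorphism. Let $\phi$ be its homogenization.

Every pattern contains both $L$ and $RR$. Hence $f(L^k)=0$ for all $k$, and $\phi(L)=0$. A word $\enc{w}$ contains no $LL$, so the reversed geodesic has no $RR$ and contributes nothing to $f\enc{w}$. In $\enc{w}$, the letters $L$ mark the beginnings of the encoded letters. Thus occurrences of patterns correspond to occurrences of $c$ or $\mk u\mk$ in $w$ that are followed by another letter. It follows that $f\enc{c^k}=k-1$, and that $|f\enc{w}-P(w)|\leq1$ if $w$ does not contain $c$. Since $P\big((u\mk)^k\big)=(k-1)p(u)$, all the claims follow.
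\end{proof}

\section{Extending $\phi$ to the Mapping Class Group}\label{Sec:Extension}

In this section, we check that the groups in Theorem~\ref{Thm:Main} are admissible. Throughout, $\phi$ is any homogeneous quasimorphism on $\PSL$ with $\phi(L)=0$. We begin with a standard fact.

\begin{lemma}\label{Lem:Transfer}
Let $\Gamma$ be a normal subgroup of finite index in $G$. A homogeneous quasimorphism $\psi$ on $\Gamma$ that is invariant under conjugation by $G$ extends to a homogeneous quasimorphism on $G$.
\end{lemma}

\begin{proof}
Choose a transversal containing the identity. For $\gamma\in\Gamma$ and $t$ in the transversal, set $f(\gamma t)=\psi(\gamma)$. We have $(\gamma t)(\gamma't')=\gamma\,(t\gamma't^{-1})\,tt'$, and there are finitely many products $tt'$. So $f$ is a quasimorphism, and its homogenization extends $\psi$.
\end{proof}

\begin{proposition}\label{Prop:Braid}
The groups $\PSL\wr\Sym(5)$ and $B_m$, $m\geq15$, are admissible.
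\end{proposition}

\begin{proof}
For the wreath product, let $\iota_j$ be the surjection onto the $j$-th factor. Then (A1) and (A2) are clear. For (A3), apply Lemma~\ref{Lem:Transfer} to the sum of $\phi$ over the five factors.

For $B_m$, let $\iota_j$ be the inclusion on the strands $3j-2$, $3j-1$, $3j$. Then (A1) holds, and braids that permute these blocks as parallel bands give (A2). For (A3), we sum over sub-braids, in the spirit of \cite{GG}. Given a pure braid $\beta$ and a set $I$ of three strands, let $\beta_I\in B_3$ be obtained by forgetting the other strands. Set
\[
\psi(\beta)=\sum_I\phi(\beta_I).
\]
This is a homogeneous quasimorphism on the pure braid group. Conjugation by an element of $B_m$ permutes the $\beta_I$ and conjugates each of them in $B_3$, so $\psi$ is invariant. If $\beta=\iota_1(\beta')$ is pure, then $\beta_I$ is a power of $\sigma_1$ for every $I\neq\{1,2,3\}$. Hence $\psi(\beta)=\phi(\beta')$. The extension given by Lemma~\ref{Lem:Transfer} satisfies (A3) by homogeneity.
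\end{proof}

Now let $G=\Map(S)$, where $S$ has genus at least $5$. Choose disjoint one-holed tori $Y_1,\dots,Y_5\subset S$, each identified with a fixed oriented model. The mapping class group of the model is $B_3$, which gives homomorphisms $\iota_j$ satisfying (A1). The complement of the tori is connected, so (A2) follows from the classification of surfaces.

To obtain (A3), we sum over subsurfaces. This follows the ideas of Bestvina, Bromberg and Fujiwara \cite{BBF2} and of Hull and Osin \cite{HO}. We give the argument because we need the exact values of the extension.

Let $\Gamma<G$ be the kernel of the action on the mod $2$ homology of the surface with its punctures filled in, and let $\calY=\Gamma\cdot Y_1$. All members of $\calY$ carry the same symplectic plane in homology, so no two of them are disjoint. Hence distinct members have intersecting boundaries. For $Z\in\calY$, let $\calC(Z)$ be the vertex set of the curve graph of $Z$, which is the Farey graph.

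The subsurface projections between members of $\calY$ satisfy the projection axioms \cite{Be}, \cite[Section 5]{BBF1}. By \cite[Theorem 4.1]{BBFS}, they can be perturbed to satisfy a stronger form of these axioms, which we now state.

\begin{theorem}[Bestvina--Bromberg--Fujiwara--Sisto]\label{Thm:BBFS}
There are $\theta>0$ and a $\Gamma$-equivariant family of non-empty sets $\pi_Z(X)\subset\calC(Z)$, for distinct $X,Z\in\calY$, each within uniformly bounded distance of the subsurface projection of $\partial X$ to $Z$, with the following properties. Write $d_Z(X,X')=\diam\big(\pi_Z(X)\cup\pi_Z(X')\big)$.
\begin{enumerate}
\item Each $\pi_Z(X)$ has diameter at most $\theta$.
\item If $X,Z,Z'$ are distinct and $d_Z(X,Z')>\theta$, then $\pi_{Z'}(X)=\pi_{Z'}(Z)$.
\item For all $X,X'$, there are only finitely many $Z$ with $d_Z(X,X')>\theta$.
\end{enumerate}
\end{theorem}

By a \emph{point} we mean a pair consisting of some $X\in\calY$ and some $x\in\calC(X)$. Set $\pi_X(x)=\{x\}$, and $\pi_Z(x)=\pi_Z(X)$ for $Z\neq X$. For every point $x$ and all $Z\neq Z'$, we then have
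\begin{equation}\label{Eq:Strong}
d_Z(x,Z')>\theta\quad\Longrightarrow\quad\pi_{Z'}(x)=\pi_{Z'}(Z).
\end{equation}
Indeed, this is the definition if $X=Z$, it is vacuous if $X=Z'$, and it is property (2) otherwise.

\begin{proposition}\label{Prop:Map}
The group $\Map(S)$ satisfies \textup{(A3)}, and hence is admissible.
\end{proposition}

\begin{proof}
We first transport $\phi$ to each $\calC(Z)$. The stabilizer of the vertex $\infty$ of the Farey graph is generated by $L$, and there is one orbit of edges. Since $\phi(L)=0$, it follows that $|\phi(g)|$ is bounded by a linear function of $d(\infty,g\infty)$.

For non-empty sets of vertices $U,V$ of diameter at most $\theta$, consider the numbers $\phi(a^{-1}b)$ with $a\infty\in U$ and $b\infty\in V$. They fill a set of uniformly bounded diameter. Let $\phi(U,V)$ be the average of its supremum and infimum. This function is antisymmetric and $\PSL$-invariant, and it is bounded in terms of $\diam(U\cup V)$. Moreover, $\phi(U,V)+\phi(V,V')+\phi(V',U)$ is uniformly bounded. By invariance, it defines a function on pairs of subsets of $\calC(Z)$ that does not depend on the orientation-preserving identification of $Z$ with the model.

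Fix $K>3\theta$, large enough for the last paragraph of the proof. For points $x,y$, set
\[
c_Z(x,y)=
\begin{cases}
\phi\big(\pi_Z(x),\pi_Z(y)\big)&\text{if }d_Z(x,y)>K,\\
0&\text{otherwise,}
\end{cases}
\qquad\qquad
F(x,y)=\sum_{Z\in\calY}c_Z(x,y).
\]
The sum is finite by property (3), and $F$ is antisymmetric and $\Gamma$-invariant.

We claim that $F(x,y)+F(y,w)+F(w,x)$ is uniformly bounded. The contribution of each single $Z$ is uniformly bounded. It is zero if two of the three projections to $Z$ coincide, or if all three distances are at most $K$. Call $Z$ \emph{exceptional} if the three projections are distinct and $d_Z(x,y)>K$. By symmetry, it suffices to show that at most two $Z$ are exceptional.

Let $Z\neq Z'$ be exceptional. One of $d_Z(x,Z')$ and $d_Z(y,Z')$ exceeds $\theta$. If the first does, then two applications of Equation~\eqref{Eq:Strong} give
\[
\pi_{Z'}(x)=\pi_{Z'}(Z)\qquad\text{and}\qquad\pi_Z(y)=\pi_Z(Z').
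\]
Write $Z\to Z'$ when these two equalities hold. If the second distance exceeds $\theta$, the same argument gives $Z'\to Z$. So any three exceptional subsurfaces can be labeled so that $Z'\to Z\to Z''$. Then $\pi_Z(Z')=\pi_Z(x)$ and $\pi_Z(Z'')=\pi_Z(y)$, so one of $d_Z(w,Z')$ and $d_Z(w,Z'')$ exceeds $\theta$. In the first case
\[
\pi_{Z'}(w)=\pi_{Z'}(Z)=\pi_{Z'}(y),
\]
and in the second case $\pi_{Z''}(w)=\pi_{Z''}(x)$. Either is a contradiction, which proves the claim.

Therefore $\gamma\mapsto F(x,\gamma x)$ is a quasimorphism on $\Gamma$. Its homogenization $\psi$ does not depend on $x$. Let $h\in\Gamma$ be supported in a one-holed torus $Y$. We show below that
\begin{equation}\label{Eq:Value}
\psi(h)=\phi(h)\ \text{ if }Y\in\calY,
\qquad\qquad
\psi(h)=0\ \text{ if }Y\notin\calY .
\end{equation}
Given this, sum $\psi(t\gamma t^{-1})$ over a transversal for $\Gamma$ in $G$. The sum is invariant under conjugation by $G$. On $\iota_1(B_3)\cap\Gamma$ it equals $\phi$ times the number of $t$ with $tY_1\in\calY$, which is positive. Dividing by this number and applying Lemma~\ref{Lem:Transfer} gives (A3).

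It remains to prove Equation~\eqref{Eq:Value}. If $Y\in\calY$, take $x\in\calC(Y)$. Only $Z=Y$ contributes to $F(x,h^kx)$, and it contributes $k\phi(h)+O(1)$. If $Y$ is disjoint from some $Z\in\calY$, then $h$ fixes the points of $\calC(Z)$, so $\psi(h)=0$.

In the remaining case, $\partial Y$ has a subsurface projection to every $Z\in\calY$. Fix a point $x$. By the distance formula \cite[Theorem 6.12]{MM}, if $K$ exceeds a constant depending only on $S$, then the set $E$ of those $Z$ with $d_Z(x,\partial Y)>K/2$ is finite. In particular $d_Z(x,\partial Y)$ is bounded over all $Z$. As $h$ preserves $\partial Y$, we have
\[
d_Z(x,h^kx)\leq d_Z(x,\partial Y)+d_{h^{-k}Z}(x,\partial Y).
\]
So only $Z\in E\cup h^kE$ contribute to $F(x,h^kx)$, each by an amount bounded independently of $k$. Hence $\psi(h)=0$.
\end{proof}

\section{The Lower Bound}\label{Sec:Lower}

In this section, we show that the words of Section~\ref{Sec:Words} are asymptotically shortest when $N$ is large. Let $\phi$ be given by Proposition~\ref{Prop:phi} and $\Psi$ by (A3). By (A2), $\Psi\circ\iota_j=\phi$ for every $j$. In particular $\Psi(z)=1$. Note that $\Psi$ does not depend on $N$.

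\begin{lemma}\label{Lem:Positive}
There is a constant $C_1$, independent of $N$, such that
\[
\Psi(s_W)\leq N|W|+C_1
\qquad\text{and}\qquad
\Psi(s_\rho)\geq N-C_1
\]
for every sequence of rules $W$ and every rule $\rho$.
\end{lemma}

\begin{proof}
The factors in Equation~\eqref{Eq:sW} commute, so
\[
\Psi(s_W)=N|W|-e(W)+2\phi\enc{\ell_W}-\phi\enc{\overline{r_W}} .
\]
There are finitely many rules, which gives the second inequality. By Proposition~\ref{Prop:phi}, the first follows once we show that
\begin{equation}\label{Eq:Key}
2P(\ell_W)\leq e(W)+P(\overline{r_W}).
\end{equation}

Consider an occurrence of $\mk u\mk$ in $\ell_W$, with $u$ a configuration. The two letters $\mk$ come from consecutive uses of the rule $(\mk,\bl\mk\bl)$, since no other left side contains $\mk$. Apart from empty rules, the rules between them are forced. One of them covers the head letter and its two neighbors, and the others copy single tape letters. These rules contribute $b(u)$ to $e(W)$. They produce an occurrence of $\mk\bl\,u'\,\bl\mk$ in $r_W$, and hence of $\mk u^+\mk$ in $\overline{r_W}$.

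By Equation~\eqref{Eq:p}, this occurrence contributes equally to the two sides of \eqref{Eq:Key}. Different occurrences involve different pairs of consecutive $\mk$-rules, so nothing on the right is used twice. All other terms on the right are non-negative.
\end{proof}

\begin{theorem}\label{Thm:Formula}
Fix an admissible group $G$, a finite generating set $\calS_0$, and a machine. For all sufficiently large $N$ and every configuration $u$,
\[
\tau_{\calS_N}(g_u)=2|u|+2+\frac{2p(u)}{N}.
\]
\end{theorem}

\begin{proof}
Let $D$ be the defect of $\Psi$, let $B=\max_{s\in\calS_0}|\Psi(s)|$, and take $N\geq\max\{3,\,C_1+B+2D\}$. By Lemma~\ref{Lem:Positive}, $\Psi(s_\rho^{-1})\leq0$ for every rule $\rho$.

Suppose $g$ is written as a word of length $n$ in $\calS_N^{\pm1}$, and that exactly $i$ of its letters are not of the form $s_\rho$. Each of these letters has $\Psi$-value at most $B$. They cut the word into $i+1$ possibly empty blocks of the form $s_W$, of total length $n-i$. By Lemma~\ref{Lem:Positive},
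\[
\Psi(g)\leq N(n-i)+(i+1)C_1+iB+2iD\leq Nn+C_1 .
\]
Applying this to the powers of $g$ gives $\tau_{\calS_N}(g)\geq\Psi(g)/N$. By Proposition~\ref{Prop:phi},
\[
\Psi(g_u)=N(2|u|+2)+2p(u).
\]
The resulting lower bound equals the upper bound of Proposition~\ref{Prop:Upper}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and \ref{Thm:Undecidable}]
The group $G$ is admissible by Propositions~\ref{Prop:Braid} and \ref{Prop:Map}. Let $\calS_0$ be the given generating set. Take a machine that simulates the following two Turing machines, using disjoint sets of head letters, and let $\calS=\calS_N$ with $N$ as in Theorem~\ref{Thm:Formula}.

The first starts from a block of $a_0=1$ symbols. In its $j$-th round, it replaces a block of length $a_{j-1}$ by one of length $a_j=2^{a_{j-1}}$, in time polynomial in $a_j$. It passes through a marked state once, at the end of each round. The time $t_j$ at which round $j$ ends is at least $a_j-1$ and at most polynomial in $a_j$. Hence $t_{j+1}/t_j\to\infty$. If $u$ is the initial configuration, then
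\[
p(u)=\sum_{j\geq1}2^{-t_j-1}.
\]
The $j$-th partial sum has denominator $2^{t_j+1}$, and it differs from $p(u)$ by a positive amount that is at most $2^{-t_{j+1}}$. So $p(u)$ is a Liouville number. By Theorem~\ref{Thm:Formula}, $\tau_\calS(g_u)$ is transcendental.

The second has an undecidable halting problem, and only its halting state is marked. From an input we can compute the initial configuration $u$ and a word for $g_u$. We have $p(u)=0$ exactly when the machine never halts. Since $0\leq 2p(u)/N<1$, Theorem~\ref{Thm:Formula} shows that this happens exactly when $\tau_\calS(g_u)$ is an integer.
\end{proof}

\begin{thebibliography}{BBFS}

\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BBF1]{BBF1} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

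\bibitem[BBF2]{BBF2} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier 66 (2016).

\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

\bibitem[Bo]{Bo} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[Br]{Br} R. Brooks, \emph{Some remarks on bounded cohomology}, in Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.

\bibitem[Ca]{Ca} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem[Ch]{Ch} R. Charney, \emph{Artin groups of finite type are biautomatic}, Math. Ann. 292 (1992).

\bibitem[Co]{Co} G. Conner, \emph{A class of finitely generated groups with irrational translation numbers}, Arch. Math. 69 (1997).

\bibitem[De]{De} T. Delzant, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. 83 (1996).

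\bibitem[GG]{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[GS]{GS} S. Gersten and H. Short, \emph{Rational subgroups of biautomatic groups}, Ann. of Math. 134 (1991).

\bibitem[Gr]{Gr} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, MSRI Publ. 8, 1987.

\bibitem[HO]{HO} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

\bibitem[Ka]{Ka} I. Kapovich, \emph{Small cancellation groups and translation numbers}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[LL]{LL} E.-K. Lee and S.-J. Lee, \emph{Translation numbers in a Garside group are rational with uniformly bounded denominators}, J. Pure Appl. Algebra 211 (2007).

\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

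\bibitem[Mi]{Mi} K. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem[RV]{RV} K. Rafi and Y. Verberne, \emph{Geodesics in the mapping class group}, Algebr. Geom. Topol. 21 (2021); arXiv:1810.12489.

\bibitem[Ro]{Ro} P. Rolli, \emph{Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem[Sa]{Sa} L. Sabalka, \emph{Geodesics in the braid group on three strands}, arXiv:math/0311153.

\end{thebibliography}

\end{document}
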